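\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[left=2.3cm,top=3cm,right=2.3cm]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{informal}{Informal version of Theorem \ref{main}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ii}{\mathtt{i}}
\newcommand{\jj}{\mathtt{j}}
\newcommand{\eps}{\varepsilon}
\newcommand{\roo}{\varrho}
\newcommand{\ua}{\overline{\alpha}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\osc}{osc}
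\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dimh}{dim_H}

\begin{document}

\title{Self-affine measures with rectifiable fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study self-affine measures on $\R^d$ with Zariski dense linear parts. If the dimension of such a measure exceeds an integer $k$, then the measure is an average of $k$-rectifiable measures whose tangent planes are the limiting orientations of the construction cylinders. No separation, domination, or projection condition is needed. The fibers are of class $C^r$ for every $r$ below the ratio $\lambda_{k+1}/\lambda_k$ of Lyapunov exponents, and under strong separation this bound is optimal in codimension one. It follows that all tangent measures at a generic point are fibered and that Rademacher's theorem holds along the fibers. It also follows that a strongly separated self-affine set in this class with dimension larger than $k$, although totally disconnected, meets a $k$-dimensional $C^1$ submanifold in a set of positive measure.
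\end{abstract}

\maketitle

\section{Introduction}

A set that looks like a union of parallel lines under magnification need not contain any substantial part of a curve. Tangents record only what happens in the limit, and the errors made at successive scales may add up. Deciding when infinitesimal flatness comes from actual curves and surfaces is the subject of rectifiability theory; see Preiss \cite{Preiss}. For a measure of fractional dimension, the appropriate question is whether it can be written as an average of rectifiable measures. Such decompositions, known as Alberti representations, govern the differentiability of Lipschitz functions; see \cite{ACP,AM,Bate,DPR}. The most familiar fractals have none. A strongly separated self-similar set meets every $C^1$ curve in a set of zero length, however large its dimension is.

Self-affine sets have a different local structure. Bandt and K\"aenm\"aki \cite{BandtK} found totally disconnected carpets whose tangent sets at generic points consist of parallel segments. K\"aenm\"aki, Koivusalo, and Rossi \cite{KKR} extended this to strongly separated planar self-affine sets that have two distinct Lyapunov exponents and whose projections in sufficiently many directions are intervals. They asked when exactly the tangents are fibered. Under various assumptions on projections, fibered tangents also appear in work on the scenery flow \cite{FFS,Kempton}, the Assouad dimension \cite{BKR}, and visible parts \cite{Rossi}. In all of these results, the fibers belong to a limit object. Meanwhile, the dimension theory of self-affine measures with sufficiently irreducible linear parts has been developed by B\'ar\'any, Hochman, and Rapaport \cite{BHR} in the plane, by Rapaport \cite{Rapaport} in $\R^3$, and very recently by Li, Pan, and Zhang \cite{LPZ} in all dimensions.

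The purpose of this article is to show that the fibers are already present in the set itself, and that the dimension alone forces them to be there. We prove this in every ambient dimension and without any assumption on projections or overlaps.

Let us describe the setting. Fix $d \ge 2$ and maps $f_i(x)=A_ix+b_i$ on $\R^d$, $i \in \{1,\ldots,m\}$, where each $A_i$ is invertible and $\|A_i\|<1$. The {\bf self-affine set} is the non-empty compact set $E=\bigcup_i f_i(E)$. It is the image of $\{1,\ldots,m\}^\N$ under the {\bf canonical projection}
\[
  \pi(i_1,i_2,\ldots)=\lim_{n\to\infty} f_{i_1}\circ\cdots\circ f_{i_n}(0).
\]
A probability vector $p$ with positive entries defines a Bernoulli measure $\nu_p$ and a {\bf self-affine measure} $\mu=\pi\nu_p$. This measure is exact dimensional \cite{Feng}, and we denote its dimension by $\dim\mu$. The linear parts are {\bf Zariski dense} if no non-zero polynomial in the matrix entries vanishes on all the products $A_{i_1}\cdots A_{i_n}$. In this case, for $\nu_p$-almost every $\ii=(i_1,i_2,\ldots)$, the span of the $k$ longest axes of the ellipsoid $A_{i_1}\cdots A_{i_n}B(0,1)$ converges to a $k$-dimensional subspace $V_k(\ii)$.

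We first state the main theorem informally. The precise version, which includes the smoothness of the fibers, is in \S\ref{sec:main}. The $k$-dimensional Hausdorff measure is denoted by $\HH^k$.

\begin{informal}
If a self-affine measure $\mu$
\begin{itemize}
\item[(1)] has Zariski dense linear parts,
\item[(2)] has dimension larger than a positive integer $k$,
\end{itemize}
then $\mu$ is an average of measures, each of which is absolutely continuous with respect to $\HH^k$ and carried by countably many $k$-dimensional $C^1$ submanifolds. The tangent plane of the fiber at $\pi(\ii)$ is $V_k(\ii)$.
\end{informal}

The first assumption holds for generic matrices. In the plane it is equivalent to strong irreducibility and proximality. It cannot be replaced by the simplicity of the Lyapunov spectrum; see Example \ref{ex:product}. The second assumption is sharp up to the endpoint, since the conclusion implies $\dim\mu \ge k$.

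The theorem gives a general answer to the question of \cite{KKR} in terms of tangent measures. Recall that a {\bf tangent measure} of $\mu$ at $x$ is a non-zero weak limit of measures $c_n\mu(x+r_n\,\cdot\,)$, where $c_n>0$ and $r_n \downarrow 0$. A {\bf tangent set} of $E$ at $x$ is a Hausdorff limit of the sets $r_n^{-1}(E-x)\cap B(0,1)$.

\begin{corollary}\label{cor:tangents}
Let $\mu$ be a self-affine measure with Zariski dense linear parts, and let $k$ be a positive integer with $k<\dim\mu$.
\begin{enumerate}
\item For $\nu_p$-almost every $\ii$, every tangent measure of $\mu$ at $\pi(\ii)$ is the product of the Lebesgue measure on $V_k(\ii)$ and a measure on $V_k(\ii)^\perp$, and every tangent set of $E$ at $\pi(\ii)$ contains $V_k(\ii)\cap B(0,1)$.
\item If $g\colon\R^d\to\R$ is Lipschitz, then for $\nu_p$-almost every $\ii$ the restriction of $g$ to $\pi(\ii)+V_k(\ii)$ is differentiable at $\pi(\ii)$.
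\item If $\dim\mu<k+1$, then there is a Lipschitz function which, for $\nu_p$-almost every $\ii$, has no directional derivative at $\pi(\ii)$ in any direction outside $V_k(\ii)$.
\end{enumerate}
\end{corollary}

Compared with \cite{KKR}, we need neither the projection condition nor separation, and the fibers may have any dimension. On the other hand, we describe completely only the part of a tangent that is seen by the measure; see Remark \ref{rem:open}.

Our last statement concerns sets only. The {\bf strong separation condition} means that the sets $f_i(E)$ are pairwise disjoint. It implies that $E$ is totally disconnected. It also implies the {\bf strong open set condition}: there is a bounded open set $O$ meeting $E$ such that the sets $f_i(O)$ are pairwise disjoint subsets of $O$.

\begin{corollary}\label{cor:sets}
Let $E$ be a self-affine set with Zariski dense linear parts which satisfies the strong open set condition, and let $k$ be a positive integer. If $\dimh E>k$, then there are $r>1$ and a $k$-dimensional $C^r$ submanifold $\Gamma\subset\R^d$ such that $\HH^k(E\cap\Gamma)>0$. In particular, $E$ is not purely $k$-unrectifiable.
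\end{corollary}

Both corollaries are proved in \S\ref{sec:discussion}.

\section{Preliminaries}

Throughout this section and the next one, the maps $f_i$ and the vector $p$ are fixed, and the linear parts are Zariski dense. After rescaling, we may assume that $E\subset B(0,1)$. We write $\ua=\max_i\|A_i\|$.

\subsection{Symbolic space}
Let $I=\{1,\ldots,m\}$. For a word $\ii=(i_1,\ldots,i_n)$ we set $A_\ii=A_{i_1}\cdots A_{i_n}$, $f_\ii=f_{i_1}\circ\cdots\circ f_{i_n}$, and $p_\ii=p_{i_1}\cdots p_{i_n}$. The sets $E_\ii=f_\ii(E)$ are the {\bf construction cylinders}. The first $n$ letters of $\ii$ are denoted by $\ii|_n$.

We also use two-sided sequences $\omega\in I^\Z$, with the left shift $\sigma$, the probability $\PP=p^\Z$, and the expectation $\EE$. The {\bf past} of $\omega$ is $(\omega_n)_{n\le0}$. We write $\omega|_n=(\omega_1,\ldots,\omega_n)$ and $x(\omega)=\pi(\omega_1,\omega_2,\ldots)$. Thus $x$ has law $\mu$, is independent of the past, and satisfies $x(\omega)=f_{\omega|_n}(x(\sigma^n\omega))$.

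The letter $\delta$ denotes a small scale, and $T=\log(1/\delta)$. Positive constants $c$ and $C$ may change from line to line and never depend on $\delta$. They may depend on an auxiliary parameter $\eps$, except in exponents of the form $\delta^{-C\eps}$. An event depending on $\delta$ is {\bf likely} if its complement has probability at most $C\delta^c$.

\subsection{Orientation of construction cylinders}
The singular values of a linear map $A$ are denoted by $\alpha_1(A)\ge\alpha_2(A)\ge\cdots$. We use the following standard facts on Zariski dense random matrix products; see \cite{BQ,BL}. There are distinct {\bf Lyapunov exponents} $0<\lambda_1<\cdots<\lambda_d$ such that, for every $\eps>0$ and every $i$,
\begin{equation}\label{eq:LD}
  \PP\bigl(|\log\alpha_i(A_{\omega|_n})+\lambda_in|>\eps n\bigr)\le Ce^{-cn}.
\end{equation}
The random walk generated by the transposes $A_i^\top$ has a unique stationary measure on each Grassmannian, and a unique stationary measure $\nu_F$ on the space of complete flags. There is a random flag $U_1\subset\cdots\subset U_d=\R^d$ with law $\nu_F$ which depends only on the past and satisfies
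\[
  U_j(\sigma\omega)=A_{\omega_1}^\top U_j(\omega).
\]
If $u_j\in\wedge^j\R^d$ is a unit $j$-vector representing $U_j$, then Guivarc'h's regularity theorem gives
\begin{equation}\label{eq:Guivarch}
  \PP\bigl(|\langle u_j,w\rangle|\le t\bigr)\le Ct^c
\end{equation}
for all unit vectors $w\in\wedge^j\R^d$ and all $t>0$. Finally, by Oseledets' theorem applied to the products $A_{\ii|_n}^\top$, the subspace $V_k(\ii)$ of the introduction exists for $\nu_p$-almost every $\ii$ and satisfies
\begin{equation}\label{eq:Oseledets}
  \lim_{n\to\infty}\tfrac1n\log\|\proj_{V_k(\ii)^\perp}A_{\ii|_n}\|=-\lambda_{k+1}.
\end{equation}
Here $\proj_U$ is the orthogonal projection onto $U$.

We abbreviate $P_j=\proj_{U_j}$ and set $U_0=\{0\}$. For any subspace $U$ and invertible matrix $A$ we have
\begin{equation}\label{eq:factor}
  \proj_UA=\proj_UA\proj_{A^\top U},
\end{equation}
and the isomorphism $\proj_UA\colon A^\top U\to U$ is the adjoint of $A^\top|_U$. In particular, these two maps have the same singular values. Let
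\[
  \lambda_*=\min\{\lambda_1,\lambda_2-\lambda_1,\ldots,\lambda_d-\lambda_{d-1}\}
  \qquad\text{and}\qquad L=2/\lambda_*.
\]

\begin{lemma}\label{lem:singular}
For every $\eps>0$, it is likely that
\[
  \delta^\eps\le e^{\lambda_in}\alpha_i(A_{\omega|_n}^\top|_{U_j})\le\delta^{-\eps}
\]
for all $0\le n\le LT$ and $1\le i\le j\le d$.
\end{lemma}

\begin{proof}
Write $A=A_{\omega|_n}$. There is a unit vector $w\in\wedge^j\R^d$, determined by $A$ and hence independent of $U_j$, such that $|(\wedge^jA^\top)u_j|\ge\alpha_1(A)\cdots\alpha_j(A)|\langle u_j,w\rangle|$. The left-hand side is the product of the numbers $\alpha_i(A^\top|_{U_j})$, each of which is at most $\alpha_i(A)$. Therefore
\[
  |\langle u_j,w\rangle|\,\alpha_i(A)\le\alpha_i(A^\top|_{U_j})\le\alpha_i(A).
\]
By \eqref{eq:Guivarch}, it is likely that $|\langle u_j,w\rangle|\ge\delta^{\eps/2}$ for all $n\le LT$. The bounds $\delta^{\eps/2}\le e^{\lambda_in}\alpha_i(A)\le\delta^{-\eps/2}$ are automatic when $n$ is less than a small multiple of $T$, and by \eqref{eq:LD} they are likely to hold for all the other $n\le LT$.
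\end{proof}

We also need the Fourier decay of $\nu_F$. Let $F=(F_1,\ldots,F_d)$ be a flag and $1\le j<d$. The flags that agree with $F$ except at $F_j$ form a circle. We denote by $\partial_j$ the derivative along this circle with respect to the angle. It is defined up to sign.

\begin{theorem}[Li \cite{Li}]\label{thm:Li}
There are $\eps_0,\eps_1>0$ such that the following holds for all large $\xi>0$. Let $\varphi$ be a real $C^2$ function of the flag $F$ which depends only on $F_j$, and let $\chi$ be a Lipschitz function of $F$ with values in $[0,1]$. If $\|\varphi\|_{C^2}\le\xi^{\eps_0}$, $\Lip(\chi)\le\xi^{\eps_0}$, and $|\partial_j\varphi|\ge\xi^{-\eps_0}$ on the support of $\chi$, then $|\int e^{i\xi\varphi}\chi\,d\nu_F|\le\xi^{-\eps_1}$.
\end{theorem}

This is a special case of \cite[Theorem 1.7]{Li} for the group $\mathrm{GL}_d$. The derivatives of $\varphi$ along the other simple roots vanish, so the hypotheses make $\varphi$ a $(C\xi^{2\eps_0},\chi)$-good function in the sense of \cite[Definition 4.1]{Li}.

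Given an orthonormal basis $v_1,\ldots,v_d$ and unit $i$-vectors $u_i$ representing the spaces $F_i$, we set $D_0(F)=1$ and
\begin{equation}\label{eq:slope}
  D_i(F)=\langle u_i,v_1\wedge\cdots\wedge v_i\rangle,\qquad
  s(F)=\frac{\langle u_j,v_1\wedge\cdots\wedge v_{j-1}\wedge v_{j+1}\rangle}{D_j(F)}.
\end{equation}
We call $s(F)$ the {\bf slope} of $F_j$. It does not depend on the choice of signs.

\begin{lemma}\label{lem:slope}
There is $0<\beta\le1$ such that $|\int e^{i\xi s}\,d\nu_F|\le C|\xi|^{-\beta}$ for all $\xi\ne0$, all $1\le j<d$, and all orthonormal bases.
\end{lemma}

\begin{proof}
Let $z_1,\ldots,z_d$ be an orthonormal basis adapted to $F$. For $a,b\in\{j,j+1\}$, let $M_{a,b}$ be the minor of the matrix $(\langle z_i,v_l\rangle)_{i,l}$ with rows $1,\ldots,j-1,a$ and columns $1,\ldots,j-1,b$. Replacing $z_j$ by $z_j\cos\theta+z_{j+1}\sin\theta$ changes the slope to
\[
  \frac{M_{j,j+1}\cos\theta+M_{j+1,j+1}\sin\theta}{M_{j,j}\cos\theta+M_{j+1,j}\sin\theta}.
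\]
By the Desnanot--Jacobi identity, $|\partial_js|=|D_{j-1}D_{j+1}|/D_j^2$.

We may assume that $\xi$ is large and positive. Put $t=\xi^{-\eps_0/4}$, and fix a smooth even function $\psi\colon\R\to[0,1]$ which vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. Set
\[
  \varphi=\psi(4D_j/t)\,s\qquad\text{and}\qquad\chi=\psi(D_{j-1}/t)\psi(D_j/t)\psi(D_{j+1}/t).
\]
Then $\varphi=s$ near the support of $\chi$, and $|\partial_j\varphi|\ge t^2$ on this support. Moreover, $\|\varphi\|_{C^2}\le Ct^{-3}$ and $\Lip(\chi)\le Ct^{-1}$, uniformly in the basis. Thus Theorem \ref{thm:Li} applies. Since $\nu_F(\chi\ne1)\le Ct^c$ by \eqref{eq:Guivarch}, the claim follows.
\end{proof}

\subsection{Entropy and counting}
Define the {\bf projection entropies} by $h_0=0$ and
\[
  h_j=H(\omega_1)-H(\omega_1\mid U_j,P_jx),\qquad 1\le j\le d,
\]
where $H$ denotes Shannon entropy. Conditioning on the whole past instead of $U_j$ gives the same number. The first equality in the next theorem is the Ledrappier--Young formula of Feng \cite{Feng}; see also \cite{BaranyK}. The second is \cite[Theorem 1.3]{LPZ}. Neither requires a separation condition.

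\begin{theorem}[Feng; Li, Pan, and Zhang]\label{thm:LPZ}
For every $1\le j\le d$, almost surely
\[
  \dim P_j\mu=\sum_{i=1}^j\frac{h_i-h_{i-1}}{\lambda_i}=\min\{j,\dim\mu\}.
\]
\end{theorem}

Consequently, if $\dim\mu>k$, then
\begin{equation}\label{eq:entropies}
  h_j-h_{j-1}=\lambda_j\qquad\text{and}\qquad h_{j+1}>h_j\qquad\text{for all }1\le j\le k.
\end{equation}
The next lemma turns the entropies into counting estimates which hold outside an event of polynomially small probability.

\begin{lemma}\label{lem:count}
For every $\eps>0$ there is a likely event $G$ with the following property for all small $\delta$. Fix a past, an index $1\le j\le d$, integers $0\le a\le b\le LT$, a word $\ii\in I^a$, and a point $y\in\R^d$. Let $J$ be the set of words $\jj\in I^{b-a}$ for which some $\omega\in G$ with the given past satisfies
\[
  \omega|_b=\ii\jj\qquad\text{and}\qquad|P_j(x(\omega)-y)|\le\delta^\eps e^{-\lambda_jb}.
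\]
Then $\sum_{\jj\in J}p_\jj\le\delta^{-\eps}e^{-(b-a)h_j}$.
\end{lemma}

\begin{proof}
It suffices to treat one index $j$. Let $\theta=\eps/(20L)$. Choose positive probability vectors $(q(i\mid U,z))_{i\in I}$, depending continuously on the $j$-plane $U$ and the point $z\in\R^d$, such that
\[
  \Psi(\omega)=\log\frac{q(\omega_1\mid U_j,P_jx)}{p_{\omega_1}}
\]
satisfies $\EE\Psi\ge h_j-\theta$. To obtain $q$, mix the conditional distribution of $\omega_1$ with a small multiple of the uniform distribution, and approximate the result in measure by continuous functions with the same lower bound.

We claim that it is likely that
\begin{equation}\label{eq:birkhoff}
  \sum_{n=a}^{b-1}\Psi(\sigma^n\omega)\ge(b-a)h_j-\eps T/2\qquad\text{for all }0\le a\le b\le LT.
\end{equation}
The function $\Psi$ is continuous in $U_j$ and $(\omega_n)_{n\ge1}$. Hence it is uniformly within $\theta$ of a continuous function $\Psi'$ of $U_j$ and $\omega|_l$, for some $l$. Since the stationary measure on the Grassmannian is unique, the Ces\`aro averages of the laws of $A_{\omega|_n}^\top U$ converge to it uniformly in $U$. So if $N$ is large, then the block sum $\sum_{n=tN}^{(t+1)N-l}\Psi'(\sigma^n\omega)$ has conditional expectation at least $N(h_j-3\theta)$, given the letters up to time $tN$. This sum is bounded and is determined by the letters up to time $(t+1)N$. If $N$ is also so large that the omitted terms contribute at most $\theta N$ to each block, the Azuma--Hoeffding inequality gives
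\[
  \PP\Bigl(\,\sum_{n=a}^{b-1}\Psi(\sigma^n\omega)<(b-a)(h_j-8\theta)\Bigr)\le Ce^{-c(b-a)}.
\]
As $\Psi$ is bounded, the inequality in \eqref{eq:birkhoff} is automatic when $b-a$ is less than a small multiple of $T$. A union bound over the other pairs proves the claim.

Let $G$ be the event that \eqref{eq:birkhoff} holds and that the bounds of Lemma \ref{lem:singular} hold with $\eps/2$. For $\jj\in I^{b-a}$, write $w=\ii\jj$ and $W_n=A_{w|_n}^\top U_j$, and set
\[
  Q(\jj)=\prod_{n=a}^{b-1}q\bigl(w_{n+1}\mid W_n,\proj_{W_n}f_{w|_n}^{-1}(y)\bigr).
\]
The condition in each factor depends only on the earlier letters, so $\sum_\jj Q(\jj)=1$. Let $\jj\in J$, and let $\omega$ be as in the statement. By \eqref{eq:factor}, for $a\le n<b$ we have
\[
  \bigl|\proj_{W_n}\bigl(f_{w|_n}^{-1}(y)-x(\sigma^n\omega)\bigr)\bigr|
  \le\frac{\delta^\eps e^{-\lambda_jb}}{\alpha_j(A_{\omega|_n}^\top|_{U_j})}\le\delta^{\eps/2}.
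\]
Since $\log q$ is uniformly continuous on compact sets, it follows for small $\delta$ that
\[
  \log\frac{Q(\jj)}{p_\jj}\ge\sum_{n=a}^{b-1}\Psi(\sigma^n\omega)-\eps T/2\ge(b-a)h_j-\eps T.
\]
Summing the resulting bound for $p_\jj$ over $J$ finishes the proof.
\end{proof}

\subsection{Idea of the proof}
To draw a fiber, we choose for each point $t$ of a $k$-plane a point of $E$ above $t$, one letter at a time. A typical cylinder of level $n$ has width about $e^{-\lambda_kn}$ or more along $V_k$, but its thickness is only about $e^{-\lambda_{k+1}n}$. Suppose that the choice of the $n$th letter can be kept constant on cubes of side $e^{-(\lambda_k+\eps)n}$. Then the jumps created at level $n$ are much smaller than these cubes, and after discarding thin neighborhoods of the faces we are left with a subset of a smooth graph. We can choose the letters in this way, and recover $\mu$ on average, if the projected cylinder measures have densities that are nearly constant on such cubes.

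The main work is therefore to prove that $P_k\mu$ has a density with a power modulus of continuity in $L^1$. This is Proposition \ref{prop:osc}. A change in the distant past tilts $U_j$ slightly, and this slides the cylinders above a given small cube past each other at different speeds. The inequality $h_{j+1}>h_j$ provides many speeds, and the Fourier decay of the tilt makes the oscillations of different cylinders almost orthogonal. This gives regularity in one direction of $U_j$; see Lemma \ref{lem:onedirection}. The other directions follow by induction on $j$.

The idea of combining non-trivial slices with a small change of direction comes from the dimension arguments of Wu \cite{Wu} and Li, Pan, and Zhang \cite{LPZ}; see also the restricted projection theorems in \cite{OS,CSWZ}. The principle that full dimension and Fourier decay together give a density is due to Shmerkin \cite{Shmerkin}. Our orthogonality estimate is modeled on the deduction of a fractal uncertainty principle from Fourier decay by Bourgain and Dyatlov \cite{BD}. Estimates in $L^1$ for the oscillation of projected measures were recently used by Algom, Rodriguez Hertz, and Wang \cite{ARW} and by Jin and Sahlsten \cite{JS}.

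\section{Main result}\label{sec:main}

We can now state the theorem precisely. If $r$ is not an integer, then $C^r$ stands for $C^{\lfloor r\rfloor,r-\lfloor r\rfloor}$. We equip $[0,1)^\N$ with the product Lebesgue measure $da$.

\begin{theorem}\label{main}
Let $\mu=\pi\nu_p$ be a self-affine measure on $\R^d$ and let $k$ be a positive integer. Suppose that
\begin{enumerate}
\item the linear parts are Zariski dense,
\item $\dim\mu>k$.
\end{enumerate}
Then there is a measurable family of probability measures $\nu_a$ on $I^\N$, $a\in[0,1)^\N$, such that $\nu_p=\int\nu_a\,da$ and the following holds for almost every $a$. The measure $\pi\nu_a$ is absolutely continuous with respect to $\HH^k$. For every $1\le r<\lambda_{k+1}/\lambda_k$, there are countably many $k$-dimensional $C^r$ submanifolds of $\R^d$ such that, for $\nu_a$-almost every $\ii$, one of them passes through $\pi(\ii)$ with tangent plane $V_k(\ii)$.
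\end{theorem}

\begin{remark}\label{rem:check}
Under the strong open set condition, $\dim\mu$ equals the Lyapunov dimension by \cite[Theorem 1.2]{LPZ}. The assumption (2) then says that $k<d$ and $-\sum_ip_i\log p_i>\lambda_1+\cdots+\lambda_k$.
\end{remark}

We assume (1) and (2) for the rest of this section. For a finite signed measure $\nu$ on a Euclidean space, let $\|\nu\|$ be its total variation, let $\Delta_v\nu=\nu(\,\cdot-v)-\nu$, and let
\[
  \|\nu\|_\delta=\sup\Bigl\{\int g\,d\nu:|g|\le1\text{ and }\Lip(g)\le\delta^{-1}\Bigr\}\le\|\nu\|.
\]
This norm does not increase under $1$-Lipschitz maps. If every point of a probability measure is moved by at most $t$, then the measure changes by at most $t/\delta$ in this norm.

\begin{lemma}\label{lem:onedirection}
Let $1\le j\le k$, and let $e$ be a unit vector in $U_j\cap U_{j-1}^\perp$. There is $\eta>0$ such that, if $\zeta$ is the normalized length measure on the segment $[-\delta^{1-\eta},\delta^{1-\eta}]e$, then
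\[
  \EE\|P_j\mu-P_j\mu*\zeta\|_\delta\le C\delta^c.
\]
\end{lemma}

\begin{proof}
Let $\kappa=\lambda_*/(4(\lambda_{j+1}-\lambda_j))\le\frac14$. Fix $\eta>0$ with $10\eta\le\kappa$ and $40\eta\lambda_d\le\log(1/\ua)$, and let $\eps>0$ be small compared with $\eta$. We may assume that $\delta$ is small. Since the norm is at most $2$, we may also restrict to likely events.

\emph{Step 1: the effect of the distant past.} Put
\[
  N=\biggl\lfloor\frac{(1-3\eta)T}{\lambda_{j+1}-\lambda_j}\biggr\rfloor
  \qquad\text{and}\qquad B=A_{\omega_0}^\top A_{\omega_{-1}}^\top\cdots A_{\omega_{1-N}}^\top.
\]
Then $U_i=BF_i$, where $F$ is the flag of $\sigma^{-N}\omega$. Let $\omega'$ be obtained from $\omega$ by resampling independently the letters $\omega_n$ with $n\le-N$. We use primes for the objects associated with $\omega'$. The sequence $\omega'$ has law $\PP$ and the same matrix $B$ as $\omega$. Given $\omega'$, the flag $F$ has law $\nu_F$.

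Choose orthonormal bases $(v_a)$ and $(e_a)$, depending only on $B$, such that $Bv_a=\alpha_ae_a$, where $\alpha_a=\alpha_a(B)$. Define $D_i$ and the slopes $s=s(F)$ and $s'=s(F')$ by \eqref{eq:slope}. By \eqref{eq:LD} and \eqref{eq:Guivarch}, it is likely that
\begin{equation}\label{eq:likely}
  \delta^\eps\le e^{\lambda_iN}\alpha_i\le\delta^{-\eps},\qquad|D_i(F')|\ge\delta^\eps,\qquad|D_i(F)|\ge\delta^\eps\qquad\text{for all }i.
\end{equation}
Assume this, and write $\tau=\alpha_{j+1}/\alpha_j$. By the choice of $N$ and $\kappa$,
\begin{equation}\label{eq:ratios}
  \delta^{1-3\eta+3\eps}\le\tau\le\delta^{1-3\eta-3\eps}
  \qquad\text{and}\qquad\alpha_b/\alpha_a\le\delta^{3\kappa+\eps}\quad\text{for }a<b.
\end{equation}
By Cramer's rule, $F_i$ is spanned by vectors $v_a+\sum_{b>i}X^{(i)}_{a,b}v_b$, $a\le i$, where $|X^{(i)}_{a,b}|\le\delta^{-\eps}$ and $X^{(j)}_{j,j+1}=s$. Hence $U_i$ is spanned by the vectors
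\begin{equation}\label{eq:span}
  e_a+\sum_{b>i}\frac{\alpha_b}{\alpha_a}X^{(i)}_{a,b}e_b,\qquad a\le i.
\end{equation}
It follows that $P_i$ is within $\delta^{2\kappa}$ of the projection onto the span of $e_1,\ldots,e_i$. In particular, $e=\pm e_j+O(\delta^{2\kappa})$.

We use the coordinates $y_a=\langle y,e_a\rangle$ and identify the span of $e_1,\ldots,e_j$ with $\R^j$. Let $\Lambda\colon\R^d\to\R^j$ be the matrix whose rows are the vectors \eqref{eq:span} with $i=j$. Its singular values are at least one, so $P_j=S\Lambda$ for a linear map $S$ with $\|S\|\le1$. For $i=j$, every coefficient in \eqref{eq:span} with $(a,b)\ne(j,j+1)$ is at most $\tau\delta^{3\kappa}$ in absolute value. Therefore $\|\Lambda-\Pi_s\|\le\delta^{1+2\kappa}$, where
\[
  \Pi_sy=(y_1,\ldots,y_{j-1},y_j+\tau sy_{j+1}).
\]
If $\zeta_0$ is the normalized length measure on $[-\delta^{1-\eta},\delta^{1-\eta}]e_j$, we obtain
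\begin{equation}\label{eq:reduction}
  \|P_j\mu-P_j\mu*\zeta\|_\delta\le\|\Lambda\mu-\Lambda\mu*\Lambda\zeta\|_\delta\le\|\Pi_s\mu-\Pi_s\mu*\zeta_0\|_\delta+\delta^\eta.
\end{equation}
The same description of the flag of $\omega'$ shows that, for $|z|\le2$,
\begin{equation}\label{eq:compare}
  |P_j'z|\le|\Pi_{s'}z|+\delta^{1+\eta}\qquad\text{and}\qquad|P_{j+1}'z|\le|\Pi_{s'}z|+2|z_{j+1}|+\delta^\eta.
\end{equation}

\emph{Step 2: counting cylinders.} Fix the past of $\omega'$ so that the first two conditions in \eqref{eq:likely} hold. Nothing in this step depends on $F$. Let $G$ be the event of Lemma \ref{lem:count}, and let $M=\lceil5\eta T/\log(1/\ua)\rceil$. Then $\lambda_jM\le T/4$, and $\diam(E_\ii)\le2\delta^{5\eta}$ for $\ii\in I^M$. For such $\ii$, define
\[
  \mu_\ii=\PP\bigl(\omega'\in G,\ \omega'|_M=\ii,\ x(\omega')\in\,\cdot\,\bigm|\text{the past of }\omega'\bigr)
  \qquad\text{and}\qquad w_\ii=p_\ii e^{Mh_j}.
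\]
Let $t_\ii$ be the coordinate $y_{j+1}$ of some point of $E_\ii$. The measure $\mu-\sum_\ii\mu_\ii$ is positive, and its total mass $\Theta$ is the conditional probability that $\omega'\notin G$. Thus $\EE\Theta\le C\delta^c$.

Partition $\R^j$ into cubes $Q$ of side $\delta^{1/2}$. Let $\mu_{\ii,Q}$ be the restriction of $\Pi_{s'}\mu_\ii$ to $Q$, and let $I_Q=\{\ii\in I^M:\mu_{\ii,Q}\ne0\}$. At most $C\delta^{-j/2}$ of the sets $I_Q$ are non-empty. Put $\gamma=(h_{j+1}-h_j)/\lambda_{j+1}$, which is positive by \eqref{eq:entropies}. We claim that, for all $z\in\R^j$ and $\ii\in I_Q$,
\begin{gather}
  \mu_{\ii,Q}(B(z,\delta^{1+\eta}))\le\delta^{-C\eps}w_\ii\delta^{j(1+\eta)},\label{eq:count1}\\
  \sum_{\jj\in I_Q}w_\jj\le\delta^{-\eps},
  \qquad\sum_{\jj\in I_Q:\,|t_\jj-t_\ii|\le\delta^\eta}w_\jj\le\delta^{\gamma\eta-C\eps}.\label{eq:count2}
\end{gather}
In each case we apply Lemma \ref{lem:count} to $\omega'$, taking for $y$ one of the points $x(\omega')$ that contribute to the left-hand side.

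For \eqref{eq:count1}, let $n_{j+1}=M$ and $n_i=\lfloor(1+\eta-2\eps)T/\lambda_i\rfloor$ for $i\le j$. By \eqref{eq:compare}, all contributing points satisfy $|P_i'(x-y)|\le3\delta^{1+\eta}\le\delta^\eps e^{-\lambda_in_i}$ for $i\le j$. We apply the lemma with index $i$ and $(a,b)=(n_{i+1},n_i)$, successively for $i=j,\ldots,1$. By \eqref{eq:entropies}, the contributing words of length $n_1$ have total probability at most
\[
  p_\ii\delta^{-j\eps}\exp\Bigl(-\sum_{i=1}^j(n_i-n_{i+1})h_i\Bigr)=w_\ii\delta^{-j\eps}\exp\Bigl(-\sum_{i=1}^j\lambda_in_i\Bigr).
\]
This gives \eqref{eq:count1}. In \eqref{eq:count2}, all contributing points satisfy $|P_j'(x-y)|\le C\delta^{1/2}\le\delta^\eps e^{-\lambda_jM}$. So the first bound is the lemma with index $j$ and $(a,b)=(0,M)$. For the second bound, let $n=\lfloor(\eta-2\eps)T/\lambda_{j+1}\rfloor\le M$. By \eqref{eq:compare}, we now also have $|P_{j+1}'(x-y)|\le C\delta^\eta\le\delta^\eps e^{-\lambda_{j+1}n}$. We use the lemma with index $j+1$ on $(0,n)$ and with index $j$ on $(n,M)$. The sum is then at most $\delta^{-2\eps}e^{-n(h_{j+1}-h_j)}$, as required.

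\emph{Step 3: averaging over the slope.} Let $\psi$ be the normalized indicator function of $B(0,\delta^{1+\eta})\subset\R^j$, and let $g_{\ii,Q}=\psi*\mu_{\ii,Q}$. By \eqref{eq:count1},
\begin{equation}\label{eq:L2}
  \|g_{\ii,Q}\|_{L^2}\le\delta^{-C\eps}w_\ii\delta^{j/4}.
\end{equation}
For every real $s$, define
\[
  \Phi_{Q,s}(z)=\sum_{\ii\in I_Q}(g_{\ii,Q}-g_{\ii,Q}*\zeta_0)\bigl(z-\tau(s-s')t_\ii e_j\bigr).
\]
On the event \eqref{eq:likely} we have $|s|,|s'|\le\delta^{-\eps}$. Then $\Phi_{Q,s}$ is supported in the concentric cube $3Q$, and
\[
  |\Pi_sy-\Pi_{s'}y-\tau(s-s')t_\ii e_j|\le4\tau\delta^{5\eta-\eps}\le\delta^{1+\eta}\qquad\text{for }y\in E_\ii.
\]
Hence, on this event, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:L1}
  \|\Pi_s\mu-\Pi_s\mu*\zeta_0\|_\delta\le2\Theta+C\delta^\eta+C\delta^{j/4}\sum_Q\|\Phi_{Q,s}\|_{L^2}.
\end{equation}

We integrate the last term over all flags $F$. By Plancherel's theorem,
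\[
  \int\|\Phi_{Q,s}\|_{L^2}^2\,d\nu_F\le\sum_{\ii,\jj\in I_Q}K_{\ii,\jj}\|g_{\ii,Q}\|_{L^2}\|g_{\jj,Q}\|_{L^2},
\]
where
\[
  K_{\ii,\jj}=\sup_{\xi\ne0}\,\Bigl|1-\frac{\sin(\delta^{1-\eta}\xi)}{\delta^{1-\eta}\xi}\Bigr|^2\,\Bigl|\int e^{i\xi\tau(t_\ii-t_\jj)s}\,d\nu_F\Bigr|\le4.
\]
The first factor in the supremum is at most $C(\delta^{1-\eta}|\xi|)^\beta$. If $|t_\ii-t_\jj|>\delta^\eta$, then Lemma \ref{lem:slope} and \eqref{eq:ratios} therefore give
\[
  K_{\ii,\jj}\le C(\delta^{1-2\eta}/\tau)^\beta\le C\delta^{\beta(\eta-3\eps)}.
\]
Together with \eqref{eq:count2} and \eqref{eq:L2}, this yields
\[
  \int\|\Phi_{Q,s}\|_{L^2}^2\,d\nu_F\le\delta^{j/2-C\eps}(\delta^{\beta\eta}+\delta^{\gamma\eta}).
\]
There are at most $C\delta^{-j/2}$ relevant cubes, so the last term of \eqref{eq:L1} has integral at most $\delta^{\min\{\beta,\gamma\}\eta/2-C\eps}$. We choose $\eps$ so that this exponent is positive. Integrating over the past of $\omega'$ and using \eqref{eq:reduction} finishes the proof.
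\end{proof}

Next we pass from one direction to all directions. Write
\[
  \osc_j(\omega,\delta)=\sup\{\|\Delta_vP_j\mu\|:v\in U_j\text{ and }|v|\le\delta\}.
\]

\begin{proposition}\label{prop:osc}
For every $1\le j\le k$, the measure $P_j\mu$ is almost surely absolutely continuous on $U_j$, and $\EE\osc_j(\omega,\delta)\le C\delta^c$.
\end{proposition}

\begin{proof}
We argue by induction on $j$. Let $Y_\delta=\sup\{\|\Delta_vP_j\mu\|_\delta:v\in U_j,\ |v|\le\delta\}$. We first prove that
\begin{equation}\label{eq:weak}
  \EE Y_\delta\le C\delta^c.
\end{equation}
Let $e$, $\eta$, and $\zeta$ be as in Lemma \ref{lem:onedirection}. By that lemma, we may replace $P_j\mu$ by $P_j\mu*\zeta$ in the definition of $Y_\delta$. Note that $\|\Delta_{te}\zeta\|\le|t|\delta^{\eta-1}$. This proves \eqref{eq:weak} for $j=1$.

Let $j\ge2$. As $\lambda_{j-1}<\lambda_j$, there is $\theta>0$ such that for every small $\delta$ we find an integer $n$ with
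\[
  e^{-\lambda_jn}\le\delta^{1+2\theta}\qquad\text{and}\qquad e^{-\lambda_{j-1}n}\ge\delta^{1-2\theta}.
\]
Write $A=A_{\omega|_n}$. Since $\mu=\sum_{\ii\in I^n}p_\ii f_\ii\mu$, it suffices to bound the expectation of $\sup_v\|\Delta_v(P_jA\mu*\zeta)\|_\delta$. We may do this on the event of Lemma \ref{lem:singular}, with $\eps$ so small that $2j\eps\le\min\{\theta,\eta/2\}$.

In this proof, primes refer to $\sigma^n\omega$, so that $U_i'=A^\top U_i$. By \eqref{eq:factor} we have $P_{j-1}Ae'=0$. Thus $P_jA\colon U_{j-1}'\oplus\R e'\to U_{j-1}\oplus\R e$ is block triangular, and $|P_jAe'|$ is the quotient of the Jacobians of $A^\top$ on $U_j$ and on $U_{j-1}$. It follows that
\[
  \|P_jA-P_jAP_{j-1}'\|=|P_jAe'|\le\delta^{-2j\eps}e^{-\lambda_jn}\le\delta^{1+\theta}.
\]
At the cost of $2\delta^\theta$, we may therefore replace $P_jA\mu$ by $RP_{j-1}'\mu$, where $R$ is the restriction of $P_jA$ to $U_{j-1}'$.

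Given $v\in U_j$ with $|v|\le\delta$, let $v'\in U_{j-1}'$ be the solution of $P_{j-1}Rv'=P_{j-1}v$. Since $P_{j-1}R$ is the adjoint of $A^\top|_{U_{j-1}}$, we have $|v'|\le\delta^{1-\eps}e^{\lambda_{j-1}n}\le\delta^\theta$. The Jacobian of $R$ is at most $\alpha_1(A)\cdots\alpha_{j-1}(A)$. Comparing it with the Jacobian of $P_{j-1}R$, we see that the Jacobian of $P_{j-1}$ on the range of $R$ is at least $\delta^{2j\eps}$. As $\|P_{j-1}\|\le1$, the same lower bound holds for its least singular value on this range. Hence $|Rv'|\le\delta^{1-2j\eps}$, and $v=Rv'+te$ with $|t|\le2\delta^{1-\eta/2}$. Consequently,
\[
  \|\Delta_v(RP_{j-1}'\mu*\zeta)\|\le\|\Delta_{v'}P_{j-1}'\mu\|+\|\Delta_{te}\zeta\|\le\osc_{j-1}(\sigma^n\omega,\delta^\theta)+2\delta^{\eta/2}.
\]
Since $\PP$ is shift invariant, the induction hypothesis gives \eqref{eq:weak}.

It remains to pass to total variation. Let $\nu=P_j\mu$, and let $\psi_\delta$ be a standard smooth mollifier on $U_j$ supported in $B(0,\delta)$. Every signed measure $\nu'$ on $U_j$ satisfies $\|\nu'*\psi_\delta\|+\|\nu'*\psi_{\delta/2}\|\le C\|\nu'\|_\delta$. So both $\nu*\psi_\delta$ and $\nu*\psi_{\delta/2}$ are within $CY_\delta$ of $\nu*\psi_\delta*\psi_{\delta/2}$ in total variation. Summing \eqref{eq:weak} over the scales $2^{-l}\delta$, we find that $\nu$ is almost surely absolutely continuous and that $\EE\|\nu-\nu*\psi_\delta\|\le C\delta^c$. Finally, $\osc_j(\omega,\delta^2)\le2\|\nu-\nu*\psi_\delta\|+C\delta$.
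\end{proof}

The proposition transfers to the construction cylinders as follows.

\begin{lemma}\label{lem:past}
There is a $k$-dimensional subspace $U$ such that $P=\proj_U$ has the following properties.
\begin{enumerate}
\item The measure $P\mu$ is absolutely continuous on $U$, and for every $\eps>0$,
\[
  \sum_{n=1}^\infty\sum_{\jj\in I^n}p_\jj\sup\bigl\{\|\Delta_vPf_\jj\mu\|:v\in U,\ |v|\le e^{-(\lambda_k+\eps)n}\bigr\}<\infty.
\]
\item For $\nu_p$-almost every $\ii$, the map $P$ is injective on $V_k(\ii)$, and $\frac1n\log\alpha_k(PA_{\ii|_n})\to-\lambda_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
We show that $U=U_k$ works for almost every past. It is enough to consider rational $\eps$. By Lemma \ref{lem:singular} with $\delta=e^{-n/L}$, the inequality $|\log\alpha_k(P_kA_{\omega|_n})+\lambda_kn|\le\eps n/2$ fails with probability at most $Ce^{-cn}$. When it holds, \eqref{eq:factor} shows that the supremum in (1) for $\jj=\omega|_n$ is at most $\osc_k(\sigma^n\omega,e^{-\eps n/2})$. By Proposition \ref{prop:osc}, the series in (1) has finite expectation. The limit in (2) follows from the Borel--Cantelli lemma. The injectivity follows from \eqref{eq:Guivarch}, since $U_k$ and $V_k$ are independent.
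\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $U$ and $P$ be as in Lemma \ref{lem:past}. For each finite word $\jj$, let $\roo_\jj$ be the density of $p_\jj Pf_\jj\mu\le P\mu$, and write $\roo$ for the density of $P\mu$. We choose Borel versions so that $\roo_\jj=\sum_{i\in I}\roo_{\jj i}$ everywhere and $\roo_\jj=0$ outside $P(E_\jj)$.

For $t\in U$ with $\roo(t)>0$ and $a=(a_1,a_2,\ldots)\in[0,1)^\N$, we define $\ii(t,a)\in I^\N$ recursively. Suppose that its first $n-1$ letters form the word $\jj$. Divide $[0,1)$ into consecutive half-open intervals of lengths $\roo_{\jj i}(t)/\roo_\jj(t)$, $i\in I$, and let the $n$th letter be the index of the interval containing $a_n$. Every prefix $\jj$ of $\ii(t,a)$ satisfies $\roo_\jj(t)>0$, and hence $t\in P(E_\jj)$. Therefore
\begin{equation}\label{eq:section}
  P\pi(\ii(t,a))=t.
\end{equation}
Let $\nu_a$ be the image of $\roo(t)\,dt$ under $t\mapsto\ii(t,a)$. For fixed $t$, the word $\ii(t,a)$ begins with $\jj$ with probability $\roo_\jj(t)/\roo(t)$. Since $\int\roo_\jj\,dt=p_\jj$, we get $\int\nu_a\,da=\nu_p$. By \eqref{eq:section}, $P\pi\nu_a=P\mu$. As $P$ maps $\HH^k$-null sets to null sets, $\pi\nu_a$ is absolutely continuous with respect to $\HH^k$.

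It remains to construct the submanifolds, and it suffices to do so for a sequence of non-integer values $r>1$ increasing to $\lambda_{k+1}/\lambda_k$. Fix such an $r$, and choose $\eps>0$ so that
\begin{equation}\label{eq:r}
  r(\lambda_k+3\eps)\le\lambda_{k+1}-\eps.
\end{equation}
Let $\mathcal D_n$ be a grid of cubes in $U$ with side $\ell_n=e^{-(\lambda_k+2\eps)n}$. We denote by a bar the operation of averaging a function over each cube of $\mathcal D_n$. Call $(t,a)$ {\bf stable at level $n$} if
\begin{itemize}
\item the distance from $t$ to the boundary of its cube in $\mathcal D_n$ is at least $\ell_n/n^2$, and
\item the $n$th letter of $\ii(t,a)$ stays the same when, in the $n$th step only, we use the lengths $\bar\roo_{\jj i}(t)/\bar\roo_\jj(t)$.
\end{itemize}
The first condition fails on a subset of $U\cap B(0,1)$ of Lebesgue measure at most $Cn^{-2}$. For the second condition, note that two probability vectors $q$ and $\bar q$ produce different letters with probability at most $m\sum_i|q_i-\bar q_i|$, and that
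\[
  \roo_\jj\sum_{i\in I}\Bigl|\frac{\roo_{\jj i}}{\roo_\jj}-\frac{\bar\roo_{\jj i}}{\bar\roo_\jj}\Bigr|\le2\sum_{i\in I}|\roo_{\jj i}-\bar\roo_{\jj i}|
\]
almost everywhere on $\{\roo_\jj>0\}$. So the second condition fails on a set whose measure with respect to $\roo(t)\,dt\,da$ is at most
\[
  2m\sum_{\jj\in I^n}\|\roo_\jj-\bar\roo_\jj\|_{L^1}\le C\sum_{\jj\in I^n}p_\jj\sup\bigl\{\|\Delta_vPf_\jj\mu\|:v\in U,\ |v|\le\sqrt k\,\ell_n\bigr\}.
\]
This is summable in $n$ by Lemma \ref{lem:past}. By the Borel--Cantelli lemma, almost every $(t,a)$ is stable at all large levels.

Fix $a$, an integer $n_0$, and a word $\jj\in I^{n_0}$. Let $K$ be the set of those $t$ for which $\ii=\ii(t,a)$ has the following properties: it begins with $\jj$; the plane $V_k(\ii)$ is the graph of a linear map $L_t\colon U\to U^\perp$ with $\|L_t\|\le n_0$; and for all $n\ge n_0$, the pair $(t,a)$ is stable at level $n$ and
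\begin{equation}\label{eq:regular}
  \alpha_k(PA_{\ii|_n})\ge e^{-(\lambda_k+\eps)n},\qquad\|\proj_{V_k(\ii)^\perp}A_{\ii|_n}\|\le e^{-(\lambda_{k+1}-\eps)n}.
\end{equation}
By \eqref{eq:Oseledets} and Lemma \ref{lem:past}, for almost every $a$ these countably many sets $K$ cover $P\mu$-almost all of $U$. For $t\in K$, write $\pi(\ii(t,a))=t+g(t)$ with $g(t)\in U^\perp$.

Let $t,t'\in K$ be distinct. By \eqref{eq:section}, the words $\ii(t,a)$ and $\ii(t',a)$ are distinct. Let $n\ge n_0$ be the length of their longest common prefix, and let $A$ be the corresponding matrix product. If $t$ and $t'$ were in the same cube of $\mathcal D_{n+1}$, then stability would force the next letters to agree. So they are in different cubes, and
\begin{equation}\label{eq:far}
  |t-t'|\ge\ell_{n+1}/(n+1)^2\ge ce^{-(\lambda_k+3\eps)n}.
\end{equation}
The linear map $N_t=\proj_{U^\perp}-L_tP$ has kernel $V_k(\ii(t,a))$ and norm at most $1+n_0$. By \eqref{eq:regular}, both $\|N_tA\|$ and $\|N_{t'}A\|$ are at most $Ce^{-(\lambda_{k+1}-\eps)n}$. The points $t'+g(t')$ and $t+g(t)$ lie in the same cylinder of level $n$, so their difference is $Az$ for some $|z|\le2$. Using \eqref{eq:r} and \eqref{eq:far}, we get
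\[
  |g(t')-g(t)-L_t(t'-t)|=|N_tAz|\le Ce^{-(\lambda_{k+1}-\eps)n}\le C|t-t'|^r.
\]
Since $(L_{t'}-L_t)PA=(N_t-N_{t'})A$, we also get
\[
  \|L_{t'}-L_t\|\le\frac{\|N_tA\|+\|N_{t'}A\|}{\alpha_k(PA)}\le Ce^{-(\lambda_{k+1}-\lambda_k-2\eps)n}\le C|t-t'|^{r-1}.
\]
These are Whitney's conditions of order $r$ for the bounded jet $(g(t),L_t,0,\ldots,0)$, and they extend to the closure of $K$ by continuity. By Whitney's extension theorem \cite[Chapter VI]{Stein}, $g$ extends to a $C^r$ map $U\to U^\perp$ whose derivative at each $t\in K$ is $L_t$. Its graph passes through $\pi(\ii(t,a))$ with tangent plane $V_k(\ii(t,a))$ for every $t\in K$. This completes the proof.
\end{proof}

\section{Discussion}\label{sec:discussion}

In this section we prove the corollaries, show that the smoothness in Theorem \ref{main} cannot be improved in general, and examine the assumptions.

Alberti and Marchese \cite{AM} associate with every finite measure $\mu$ on $\R^d$ a field of subspaces $V(\mu,x)$, called the {\bf decomposability bundle}. We use the following facts.
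\begin{itemize}
\item[(a)] If $\mu=\int\mu_a\,da$, where $\mu_a$ is absolutely continuous with respect to $\HH^k$ on a $k$-rectifiable set $S_a$, then $V(\mu,x)$ contains the approximate tangent plane of $S_a$ at $x$ for almost every $a$ and $\mu_a$-almost every $x$; see \cite[Proposition 2.9]{AM}.
\item[(b)] Every Lipschitz function is differentiable along $V(\mu,x)$ at $\mu$-almost every $x$. Some Lipschitz function has, at $\mu$-almost every $x$, no directional derivative in any direction outside $V(\mu,x)$; see \cite[Theorem 1.1]{AM}.
\item[(c)] At $\mu$-almost every $x$, every tangent measure is the product of the Lebesgue measure on $V(\mu,x)$ and a measure on $V(\mu,x)^\perp$; see \cite[Proposition 2.9]{DM}.
\item[(d)] If every Lipschitz function on $\R^n$ is differentiable almost everywhere with respect to a finite measure, then this measure is absolutely continuous; see \cite{DPR}.
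\end{itemize}

\begin{proof}[Proof of Corollary \ref{cor:tangents}]
By Theorem \ref{main} and (a), we have $V_k(\ii)\subset V(\mu,\pi(\ii))$ for $\nu_p$-almost every $\ii$. So (2) and the claim on tangent measures follow from (b) and (c). Moreover, $\pi(\ii)$ is almost surely an $\HH^k$-density point of $E\cap\Gamma$ for a $C^1$ submanifold $\Gamma$ whose tangent plane there is $V_k(\ii)$. This gives the claim on tangent sets.

To prove (3), by (b) it suffices to show that $\dim V(\mu,x)\le k$ almost everywhere. If this fails, then there are a coordinate $(k+1)$-plane $W$ and a set $S$ with $\mu(S)>0$ such that $\proj_WV(\mu,x)=W$ for all $x\in S$. Applying (b) to $g\circ\proj_W$, we see that every Lipschitz function $g$ on $W$ is differentiable almost everywhere with respect to $\proj_W(\mu|_S)$. By (d), this measure is absolutely continuous on $W$. This contradicts $\dim\mu<k+1$.
\end{proof}

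\begin{proof}[Proof of Corollary \ref{cor:sets}]
The compositions of any fixed length form a system which has attractor $E$ and satisfies the strong open set condition. Its linear parts are Zariski dense, because the Zariski closure of the semigroup they generate has finite index in the connected algebraic group $\mathrm{GL}_d$. By Theorem \ref{main} and Remark \ref{rem:check}, it suffices to find positive weights on such a system whose entropy exceeds the sum of the first $k$ Lyapunov exponents. Much more is known \cite{MS}, but there is a short direct argument.

The affinity dimension is at least $\dimh E>k$ by \cite{Falconer}. Hence there is $c_0>0$ such that
\[
  Z_n=\sum_{\ii\in I^n}\|{\wedge^kA_\ii}\|\ge e^{c_0n}\qquad\text{for all }n.
\]
Let $\theta>0$. If $\jj$ is uniformly distributed in $I^l$, then the direction of $(\wedge^kA_\jj)u$ converges in law as $l\to\infty$, uniformly in the unit vector $u\in\wedge^k\R^d$, to a measure which gives no mass to hyperplanes; see \cite[Chapter III]{BL}. So there are $l$ and $0<b<1$ such that, for all unit vectors $u$ and $w$, the inequality $|\langle(\wedge^kA_\jj)u,w\rangle|\ge b$ holds for all but a proportion $\theta$ of the words $\jj\in I^l$.

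For $\ii\in I^n$ and $\jj\in I^l$, give the word $\ii\jj$ the weight $q_{\ii\jj}=\|{\wedge^kA_\ii}\|/(Z_nm^l)$. Write $\chi=-\sum q_{\ii\jj}\log\|{\wedge^kA_\ii}\|$. The entropy of $q$ is at least $\chi+c_0n$. Taking for $w$ a unit vector on which $\wedge^kA_\ii$ attains its norm, we get
\[
  \sum q_{\ii\jj}\log|(\wedge^kA_{\ii\jj})u|\ge-\chi+\log b-C\theta(n+l)
\]
for every unit vector $u$, where $C$ depends only on the matrices $A_i$. Thus the first $k$ Lyapunov exponents of $q$ have sum at most $\chi-\log b+C\theta(n+l)$. It remains to choose $\theta<c_0/C$ and then $n$ large.
\end{proof}

The next proposition shows that, under strong separation and for $k=d-1$, the bound $\lambda_{k+1}/\lambda_k$ in Theorem \ref{main} cannot be replaced by any larger number. This applies in particular in the plane.

\begin{proposition}\label{prop:sharp}
Suppose that the strong separation condition holds, $1\le k<d$, and $r>\lambda_d/\lambda_k$. Then there is a Borel set $E'\subset E$ with $\mu(E')=1$ such that $\HH^k(E'\cap\Gamma)=0$ for every $k$-dimensional $C^r$ submanifold $\Gamma$.
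\end{proposition}

\begin{proof}
Let $E'$ consist of the points $\pi(\ii)$ for which $\frac1n\log\alpha_j(A_{\ii|_n})\to-\lambda_j$ for all $j$. Suppose that $\HH^k(E'\cap\Gamma)>0$. Then there is a local $C^r$ parametrization $g$ of $\Gamma$ such that $g(0)=\pi(\ii)\in E'$ and $0$ is a Lebesgue density point of $g^{-1}(E)\subset\R^k$. Let $q$ be the Taylor polynomial of $g-g(0)$ at $0$ of degree $\lfloor r\rfloor$. Let $3b$ be the least distance between two of the sets $f_i(E)$. Since the maps $f_i^{-1}$ expand distances, every point of $f_{\ii|_n}^{-1}(E)$ within distance $2b$ of $E$ belongs to $E$.

Choose $t_n$ so that $\max_{|z|\le t_n}|A_{\ii|_n}^{-1}q(z)|=b$. The derivative $Dq(0)$ has rank $k$, so $\|A_{\ii|_n}^{-1}Dq(0)\|\ge c/\alpha_k(A_{\ii|_n})$. All norms on the polynomials of a given degree are equivalent, and hence $t_n\le C\alpha_k(A_{\ii|_n})$. By the choice of $r$, it follows that $\|A_{\ii|_n}^{-1}\|t_n^r\to0$. So a subsequence of the maps $z\mapsto f_{\ii|_n}^{-1}(g(t_nz))$ converges uniformly on the unit ball to a non-constant polynomial map. For large $n$, these maps send $z$ into $E$ whenever $g(t_nz)\in E$. Since $0$ is a density point, the limit maps the whole unit ball into $E$. This is impossible, because $E$ is totally disconnected.
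\end{proof}

For similarities, the same argument works for $C^1$ curves and at every point. This recovers the pure unrectifiability of strongly separated self-similar sets mentioned in the introduction. The following example shows how unstable this property is.

\begin{example}\label{ex:product}
Let $C_t\subset[0,1]$ be the central Cantor set with contraction ratio $t<\frac12$. A product $C_{t_1}\times\cdots\times C_{t_d}$ is purely $1$-unrectifiable, since all its projections to the coordinate axes are null. In particular, this holds for the set $C_{1/3}\times C_{1/4}$ considered in \cite{KKR}, whose natural measure has distinct Lyapunov exponents and dimension larger than one. So some irreducibility is needed in Theorem \ref{main}.

Now choose $t$ so that the $d$-fold product of $C_t$ has dimension larger than $d-1$. An arbitrarily small perturbation of its $2^d$ generating maps makes the linear parts Zariski dense. Strong separation persists, and so does the inequality of Remark \ref{rem:check} for equal weights and $k=d-1$. The perturbed Cantor set therefore meets a $C^1$ hypersurface in a set of positive area, and its natural measure is an average of $(d-1)$-rectifiable measures.
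\end{example}

\begin{remark}
The law of $V_k$ is stationary for the matrices $A_i$, so it also satisfies \eqref{eq:Guivarch}. Hence, for each fixed $k$-plane $W$, the map $\proj_W$ is almost surely injective on $V_k(\ii)$. Applying the area formula on the fibers, we see that $\proj_W\mu$ is absolutely continuous for every $W$ under the assumptions of Theorem \ref{main}. For $d=2$, this was proved in \cite{ARW} when the correlation dimension of $\mu$ and the Frostman exponent of $\nu_F$ add up to more than two.
\end{remark}

\begin{remark}\label{rem:open}
Our results do not decide the borderline case $\dim\mu=k$, where the inequality $h_{k+1}>h_k$ used in \eqref{eq:count2} fails. Also, a tangent set of $E$ may have parts that carry a vanishing proportion of $\mu$. Corollary \ref{cor:tangents} does not assert that these parts are fibered.
\end{remark}

\end{document}
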